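\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=3cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

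\begin{document}
\title{\textbf{On the algebraicity of the moduli stack of holonomic $\D$-modules}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth variety over an algebraically closed field of characteristic zero. We show that the holonomic $\D$-modules on $X$ with prescribed formal type along every curve form a formal algebraic stack of finite type. The singularities are arbitrary and may be irregular. The reduction of this stack has a separated good moduli space, which parametrizes semisimple modules.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a smooth connected variety over an algebraically closed field $k$ of characteristic $0$. If $X$ is projective, the integrable connections of a given rank on $X$ form an algebraic stack of finite type \cite{Sim}. When poles are allowed, some local data must be fixed. For logarithmic $G$-connections on a curve, Fernandez Herrero \cite{FH} obtained a stack of finite type by fixing the conjugacy classes of the residues.

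Connections with poles belong to the larger category of holonomic $\D$-modules, on which direct images, inverse images and the Fourier transform act. Kontsevich \cite[\S4.2]{Kon} predicted that every holonomic module lies in a natural algebraic moduli stack. Over $\mathbb{C}$ the Riemann--Hilbert correspondence indicates the analytic structure of such a stack, but it gives the wrong algebraic structure. There are two obstacles to a direct construction. A holonomic module is usually not coherent over $\cO_X$, and the functor of all flat families is not algebraic (Example \ref{ex}).

We replace the residue classes by the following invariant. Pull back a holonomic module $M$ to a smooth curve, and complete at a point of the compactified curve. This gives a class in the Grothendieck group of connections over $k((t))$. The collection of all these classes is the \emph{type} of $M$. Let $\Hol_\tau(X)$ be the stack of flat coherent families of $\D_X$-modules whose fibers are holonomic of type $\tau$.

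\begin{thm*}[= Theorems \ref{thm:main}, \ref{thm:ops}, \ref{thm:gms}]
Let $\tau$ be the type of a holonomic $\D_X$-module.
\begin{enumerate}[(i)]
\item $\Hol_\tau(X)$ is a formal quotient stack of finite type. In particular it is an increasing union, along nilpotent closed immersions, of algebraic stacks of finite type over $k$ with affine diagonal.
\item The complex $\RHom$ between any two families of constant type is perfect and commutes with base change. Duality acts on $\coprod_\tau\Hol_\tau(X)$, and so does the Fourier transform if $X=\mathbb{A}^n$.
\item The reduction of $\Hol_\tau(X)$ has a separated good moduli space. Its $k$-points are the isomorphism classes of semisimple modules of type $\tau$.
\end{enumerate}
\end{thm*}

We do not assume that $X$ is proper, and there is no condition on the singularities. The stack contains all infinitesimal deformations of each of its points $M$, so its tangent space at $M$ is $\Ext^1(M,M)$. This is why it is formal: the exponents can move infinitesimally. Kontsevich's prediction also lets the exponents move freely. Example \ref{ex} shows that no algebraic stack in the usual sense can do so, and we establish the prediction with the exponents fixed.

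Nitsure and Sabbah \cite{NS} studied the moduli problem for regular holonomic modules with singularities on a smooth divisor, and Nitsure \cite{Nit99} extended this to normal crossings. They parametrize auxiliary objects called pre-$\D$-modules. Pantev and To\"en \cite{PT} studied connections on an open variety with fixed restriction to the formal boundary. On the Betti side there are moduli stacks of perverse sheaves \cite{HPT} and of Stokes data \cite{PoT}, as well as good moduli spaces \cite{Lam}.

The closest earlier result is Mochizuki's boundedness theorem \cite{Moc26}. For projective $X$, he shows that the holonomic modules whose characteristic cycle is dominated by a given cycle all occur in one flat family over a variety. That statement covers many types at once, but the family is not asserted to have a universal property. The Main Theorem describes all families of a given type, over any base, and their isomorphisms. Our proof does not depend on \cite{Moc26}.

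Section \ref{sec:conn} treats connections on an open variety. We apply the theorem of Kedlaya and Mochizuki to a single connection of the given type, and deduce that every family of that type has a canonical locally free lattice. Section \ref{sec:hol} treats general modules by induction on the support, using Beilinson's gluing construction \cite{Bei87} in families. The induction requires that the nearby cycles of a family again have locally constant type. We get this by characterizing constancy of the type through a coherence property that passes to quotients.

\section{Preliminaries}

\subsection{Notation}

Varieties are separated and of finite type over $k$. Throughout, $A$ is a finitely generated $k$-algebra, $S=\Spec A$, and $z$ is a closed point of $S$. Stacks are defined on such $S$, and are extended to other algebras by filtered colimits.

Set $\D_{X,A}=\D_X\otimes_kA$. Modules over it are left modules, quasicoherent over $\cO_X$. \emph{Coherent} means locally finitely generated over $\D_{X,A}$, and \emph{flat} means flat over $A$. We write $M_z=M\otimes_Ak(z)$ and $M(s)=M\otimes_kk(s)$.

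We use the formalism of \cite{HTT}, with direct image $f_+$ and inverse image $Lf^*$. Kashiwara's equivalence, base change, the projection formula and the coherence of projective direct images hold over any Noetherian $k$-algebra, with the same proofs. If $A$ is a domain and $X$ is affine, a coherent module becomes $A$-free after inverting a nonzero element of $A$. This is generic freeness for the graded module of a good filtration.

A \emph{connection} is a vector bundle with an integrable connection. A \emph{family of connections} on $V$ is a vector bundle on $V\times S$ with an integrable connection relative to $S$. We put $e^\varphi=(\cO,d+d\varphi)$. By the Turrittin--Levelt theorem, a connection over $K((t))$ becomes a sum of terms $e^\varphi\otimes(\text{regular})$ after extending $K$ and adjoining a root of $t$. The polar parts of the $\varphi$ are its \emph{exponential factors}. When no root of $t$ is needed, the residue eigenvalues of the regular pieces, taken modulo $\Z$, are its \emph{exponents}.

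\begin{defn}
A \emph{formal quotient stack of finite type} is a stack with a schematic affine morphism of finite type to the formal completion of a stack $[Q/G]$ along a closed substack. Here $Q$ is a quasiprojective scheme and $G$ is a product of general linear groups.
\end{defn}

Such a stack is the union of the preimages of the infinitesimal neighborhoods of the closed substack. Each preimage is the quotient of a quasiprojective scheme by $G$. The class of these stacks is closed under finite products and finite disjoint unions. A stack that is affine of finite type over a member of the class is again a member.

\subsection{Types and families}

A \emph{germ} on $X$ is a pair $(c,p)$, where $c:C\to X$ is a morphism from a smooth connected curve and $p$ is a point of the smooth completion of $C$. The morphism $c$ may be constant. Let $K_p$ be the completion of $k(C)$ at $p$.

\begin{defn}
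The \emph{type} of a holonomic module $M$ is the function
\[\tau_M(c,p)=\sum_i(-1)^i\,[H^i(Lc^*M)\otimes K_p],\]
whose value lies in the Grothendieck group of connections over $K_p$. A \emph{family of type $\tau$} over $A$ is a flat coherent $\D_{X,A}$-module all of whose fibers $M_z$ are holonomic of type $\tau$. These families form a stack $\Hol_\tau(X)$. A flat coherent module with holonomic fibers is \emph{isosingular} if the type of $M_z$ is locally constant in $z$.
\end{defn}

The word is borrowed from \cite{Kon}, where it has a wider meaning. Types are additive in exact sequences. Constant germs record the Euler characteristics $\chi_M(x)=\chi(Lx^*M)$ at the points $x\in X$. If $i:V\to X$ is an affine immersion of codimension $d$, then $\tau_{i_+E}$ equals $(-1)^d\tau_E$ on germs that lie generically in $V$, and vanishes on the others.

The type of a connection determines its exponential factors and exponents along every germ. It also determines the types of its dual, of its pullbacks, and of its tensor product with a given connection.

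We say that $\tau$ \emph{satisfies} (F) if two conditions hold: $\Hol_\tau(X)$ is a formal quotient stack of finite type, and for each family $M$ of type $\tau$ the functor $\End(M)$ is an affine $S$-scheme of finite type. The functor $\Hom(M,N)$ is a retract of $\End(M\oplus N)$. So if the type of $M\oplus N$ satisfies (F), then $\Hom(M,N)$ and $\mathrm{Isom}(M,N)$ are affine of finite type.

\subsection{Two fiberwise criteria}

\begin{lemma}\label{lem:fiber}
Let $K$ be a bounded above complex of $\D_{X,A}$-modules with coherent cohomology, and let $i\in\Z$. If $H^i(K\otimes^L_Ak(z))=0$ for all $z$, then $H^i(K\otimes^L_AN)=0$ for every $A$-module $N$.
\end{lemma}
\begin{proof}
We may take $X$ affine and $N=A/\fp$ with $\fp$ prime. By Noetherian induction, we may assume the result for finitely generated modules with smaller support. Put $K'=K\otimes^LA/\fp$.

Apply generic freeness to the modules $H^j(K')$ with $j\geq i$. For general $z\in V(\fp)$ we get $H^i(K')_z=H^i(K\otimes^Lk(z))=0$. So $H^i(K')$ is killed by some $a\notin\fp$. On the other hand $a$ acts surjectively on it, because $H^i(K\otimes^LA/(\fp,a))=0$.
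\end{proof}

\begin{lemma}\label{lem:smooth}
Let $V$ be a smooth connected variety.
\begin{enumerate}[(i)]
\item The support of a holonomic module is determined by its type.
\item A holonomic module on $V$ that has the type of a connection is a connection.
\item A flat coherent $\D_{V,A}$-module whose fibers are connections of rank $r$ is a family of connections.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) At a general point of a component of the support, $\chi_M$ is a nonzero rank up to sign. Thus the support is the closure of $\{\chi_M\neq0\}$.

\medskip\noindent
(ii) Let $r$ be the rank, and let $H\subset V$ be a prime divisor. Take a curve transversal to $H$ at a general point $p$. It is noncharacteristic for $M$, and the restriction of $M$ to it is regular at $p$. Hence $\chi_M(p)=r-\mu$, where $\mu$ is the multiplicity of the conormal of $H$ in the characteristic cycle. Since $\chi_M(p)=r$, we have $\mu=0$.

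So $M$ is a connection outside a subset of codimension at least $2$. This connection extends to a connection $E$ on $V$. The natural map $M\to E$ is surjective, since a quotient of a connection is a connection. Its kernel has $\chi=0$ everywhere, so it vanishes.

\medskip\noindent
(iii) Assume that $V$ is affine, and set $R=\cO(V)\otimes A$. For a prime $\fp$ of $A$, apply generic freeness to the graded pieces of a good filtration of $M/\fp M$. A general closed fiber is $\cO$-coherent, so the pieces of large degree vanish over a dense open subset of $\Spec A/\fp$. Over a smaller dense open subset, $M/\fp M$ is locally free of rank $r$. Since $M$ is $A$-flat, the derived fiber of $M$ at every prime of $R$ is an $r$-dimensional space in degree $0$. In particular $M$ is $R$-flat.

Let $\mathfrak m\subset R$ be maximal. Choose a map $R^r\to M$ that is bijective modulo $\mathfrak m$. It is universally injective over $R_{\mathfrak m}$. Its cokernel there is flat with zero fibers, hence zero. The derivatives of the $r$ chosen sections, and a finite set of $\D$-module generators of $M$, therefore lie in the span of these sections on a neighborhood of $\mathfrak m$. So $M$ is $\cO$-coherent, and thus locally free.
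\end{proof}

\subsection{Universally coherent modules}

The next definition is modeled on Caro's overcoherent arithmetic $\D$-modules \cite{Car}.

\begin{defn}
A $\D_{X,A}$-module $M$ is \emph{universally coherent} if
\[\iota_*\big(F\otimes h^*M(s)\,g^s\big)\]
is coherent over $\D_Y\otimes A\otimes k(s)$ for all of the following data: a smooth morphism $h:U\to X$ with $U$ affine, a connection $F$ on $U$, a unit $g\in\cO(U)^\times$, and an open immersion $\iota:U\to Y$ into a smooth variety.
\end{defn}

The displayed functor is exact in $M$. So universally coherent modules are closed under subquotients and extensions. They are coherent, and they are stable under base change in $A$ and under twisting by connections. The property is local on $X$. Indeed it is preserved by restriction to open subsets and by direct image from affine open subsets, and $M$ embeds in the sum of its localizations for a finite affine cover.

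\begin{lemma}\label{lem:ops}
For a morphism $f:X\to X'$ of smooth varieties, the functors $H^if_+$ and $H^iLf^*$ preserve universal coherence.
\end{lemma}
\begin{proof}
Using \v{C}ech resolutions, we may assume that $X$, $X'$ and the test variety $Y$ are affine.

For $f_+$, embed $U\times_{X'}X$ as an open subset of a smooth variety that is projective over $Y$. By base change and the projection formula, the module to be tested is a cohomology module of the direct image of a coherent module on this variety.

For $Lf^*$, put $c=f\circ h:U\to X'$, and choose a smooth projective compactification $\overline{X}{}'$. The local cohomology of $(M\boxtimes F)(s)g^s$ along the graph of $c$ in $X'\times U$ is computed by a \v{C}ech complex of localizations. By hypothesis, the terms of this complex have coherent direct image on $\overline{X}{}'\times Y$. The further direct image to $Y$ is a shift of $\iota_*(F\otimes Lc^*M(s)g^s)$.
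\end{proof}

\begin{lemma}\label{lem:b}
Let $X$ be affine, let $f\in\cO(X)$, and let $M$ be universally coherent on $X_f$. Let $M_0\subset M$ be a finitely generated $\cO(X)\otimes A$-submodule that generates $M$ over $\D_{X_f,A}$. There is a nonzero $b\in k[s]$ such that
\[b(s+j)\,f^jM_0f^s\subset\D_{X,A}[s]\cdot f^{j+1}M_0f^s\qquad\text{for all }j\in\Z.\]
\end{lemma}
\begin{proof}
This is Bernstein's argument. By coherence, $M(s)f^s$ is generated on $X$ by $f^{-a}M_0f^s$ for some $a$. The substitution $s\mapsto s+1$ commutes with $\D_{X,A}$, so $fM_0f^s$ generates as well. Clearing denominators gives the case $j=0$, and the same substitution gives the other cases.
\end{proof}

\begin{prop}\label{prop:const}
A flat universally coherent module with holonomic fibers is isosingular.
\end{prop}
\begin{proof}
Joining points of $S$ by chains of curves, we may assume that $S$ is a smooth connected curve. Fix a germ $(c,p)$ and a simple connection $T$ over $K_p$. We must show that the multiplicity of $T$ in $\tau_{M_z}(c,p)$ does not depend on $z$.

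Let $u$ denote the multiplicity of the trivial connection. The multiplicity of $T$ in a formal connection $T'$ is $u(T^\vee\otimes T')$. Shrink $C$ so that $p\notin C$, the curve $C^+=C\cup\{p\}$ is affine, and $C^+$ has an \'etale coordinate $t$ vanishing only at $p$. The connection $T^\vee$ has a matrix over $k[t,t^{-1}]$, so it is the completion of a connection $F$ on $C$.

We construct an exact $A$-linear functor $\psi$ from universally coherent modules $N$ on $C$ to finitely generated $A$-modules. Let $V_0$ be the Noetherian ring generated by $\cO(C^+)\otimes A$ and $\theta=t\partial_t$. Choose a finitely generated $V_0$-submodule $\Lambda\subset N$ with $\Lambda[1/t]=N$. The map
\[N[s]t^s\to N,\qquad \textstyle\sum s^jn_jt^s\mapsto\sum(-\theta-1)^jn_j,\]
kills the image of $\partial_t$, so it sends $\D_{C^+,A}[s]\cdot t\Lambda t^s$ into $t\Lambda$. By Lemma \ref{lem:b}, a nonzero polynomial in $k[\theta]$ kills $\Lambda/t\Lambda$.

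Let $\psi(N)$ be the generalized kernel of $\theta$ on $t^{-a}\Lambda/t^a\Lambda$ for $a\gg0$. It is finitely generated over $A$. It does not depend on $a$ or $\Lambda$, because $\theta$ is invertible on $t^j\Lambda/t^{j+1}\Lambda$ for $|j|\gg0$. The functor $\psi$ is exact, because $\Lambda$ induces lattices of the same kind in submodules and quotients. If $N$ is holonomic over $k$, then $\psi(N)$ is its space of unipotent nearby cycles, which has dimension $u(N\otimes K_p)$.

The modules $N^i=F\otimes H^i(Lc^*M)$ are universally coherent by Lemma \ref{lem:ops}. If $\pi$ is a local parameter at $z$, then $Lc^*M_z$ is the cone of $\pi$ on $Lc^*M$. The multiplicity in question is therefore
\[\sum_i(-1)^i\big(\dim\psi(N^i)/\pi-\dim\psi(N^i)[\pi]\big)=\sum_i(-1)^i\operatorname{rank}_A\psi(N^i),\]
which is independent of $z$.
\end{proof}

\section{The moduli stack of connections of fixed type}\label{sec:conn}

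\subsection{Exponential factors}

We use the theorem of Kedlaya and Mochizuki in the following form; see \cite[Thm.~8.1.3]{Ked}, \cite[Thm.~16.2.1]{Moc11} and \cite[\S2]{ES}. Let $E_0$ be a connection on a smooth affine variety. There is a smooth projective compactification $Y_0$, with simple normal crossings boundary, that has the following property. At each closed point of the boundary, after adjoining roots of the equations of the boundary components, the formal completion of $E_0$ is a sum of terms $e^\varphi\otimes(\text{regular})$.

\begin{lemma}\label{lem:factors}
Let $E_0$ be a connection on a smooth connected variety. There are a dense affine open subset $V^\circ$, a connected finite \'etale Galois cover $V\to V^\circ$, and a finite set $\cI\subset\cO(V)$ containing $0$, with the following property. For every germ $(c,p)$ on $V$, the exponential factors of $c^*E_0$ at $p$ are among the polar parts of the functions $\varphi\circ c$ with $\varphi\in\cI$.
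\end{lemma}
\begin{proof}
We may assume that the variety is affine. Cover $Y_0$ by finitely many charts with \'etale coordinates $x_1,\dots,x_n$ in which the boundary is a union of coordinate hypersurfaces. Let $y$ be a point of a chart, lying on the boundary components $x_i=0$ for $i\in I$. Let $T_i$ be the operator on Puiseux series at $y$ that keeps the terms with a negative power of $x_i$. A series $\varphi$ occurring in the decomposition at $y$ differs by a series without poles from
\[\widetilde\varphi=\sum_{\emptyset\neq J\subset I}(-1)^{|J|+1}\Big(\prod_{i\in J}T_i\Big)\varphi .\]

The series $T_i\varphi$ is an exponential factor of $E_0$ at the generic point of $x_i=0$. So it is a root of a nonzero polynomial over $k(x_1,\dots,x_n)$ that does not depend on $y$. More generally, suppose that a series $\xi$ is a root of such a polynomial $P$. Then $T_j\xi$ is the polar part of one of the finitely many Puiseux roots of $P$ in the variable $x_j$. These roots have coefficients algebraic over $k(x_i:i\neq j)$. So $T_j\xi$ is a root of a nonzero polynomial that depends only on $P$ and $j$.

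It follows that all the series $\widetilde\varphi$, for all $y$, are roots of one monic separable polynomial $P$ over the function field. We may assume that $P(0)=0$. Take an affine $V^\circ$ on which $P$ is regular with invertible discriminant. Let $V$ be the splitting cover of $P$, and let $\cI$ be its set of roots.

A germ on $V$ is centered at some $y\in Y_0$. After a ramification it lifts to the ring of Puiseux series at $y$. Each $\widetilde\varphi$ then pulls back to a root of $c^*P$, and so to $\varphi'\circ c$ for some $\varphi'\in\cI$.
\end{proof}

For the rest of this section we fix $V$ and $\cI$ as in the lemma. Let $\tau$ be the type of $E_0|_V$, and let $r$ be its rank. Choose a smooth projective compactification $j:V\to Y$ with simple normal crossings boundary $D=\bigcup D_i$. We require that, for every subset $\cJ\subset\cI$, the fractional ideal generated by $1$ and the differences of elements of $\cJ$ is invertible. By resolution of singularities, such a $Y$ can be chosen to dominate any given compactification. At a point of $D$, each $\varphi\in\cI$ is either regular or a unit divided by a monomial in the boundary equations.

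Choose \'etale coordinates at the generic point of $D_i$, the first of which is an equation $t$ of $D_i$. They identify the completed local ring with $F_i[[t]]$, where $F_i=k(D_i)$. Put $\theta=t\partial_t$ and $B_i=A\otimes_kF_i$. Let $\cI_i\subset\cI$ be a set of representatives for the polar parts along $D_i$.

\begin{lemma}\label{lem:generic}
There is a finite set $\Sigma\subset k$, injecting into $k/\Z$, with the following property. Let $E$ be a family of type $\tau$ over a domain $A$, and let $K=\operatorname{Frac}B_i$. Then $(E\otimes K((t)),\nabla_\theta)$ has its exponential factors in $\cI_i$ and its exponents in $\Sigma+\Z$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:smooth}, $E$ is a family of connections. After extending $K$ and adjoining a root $t'$ of $t$, a change of basis with Laurent polynomial entries brings $\nabla_\theta$ to its Turrittin--Levelt normal form modulo $t'$. This truncation determines the exponential factors and the exponents. It spreads out over an irreducible variety $T$ dominating $S\times D_i$. At a general closed point of $T$, lying over $(z,y)$, it specializes to the normal form of $E_z$ on the coordinate curve through $y$.

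Each generic exponential factor thus agrees with an element of the finite set $\cI_i$ at all general points of $T$. So it belongs to $\cI_i$.

The exponents of $E_0$ along the $D_i$ are constants, since the residues commute with the tangential derivations. Let $\Sigma$ be a set of representatives for them. An exponent of $E$ is a function on $T$ whose general values lie in $\Sigma+\Z$. A nonconstant function omits only finitely many values, so this function is constant.
\end{proof}

Let $q$ be the monic polynomial whose roots are the elements of $\Sigma$.

\subsection{Formal connections in families}

\begin{lemma}\label{lem:linear}
\leavevmode
\begin{enumerate}[(i)]
\item Let $R$ be a Noetherian algebra over a field $F\supset k$, complete with respect to an ideal $\fa$. Let $P$ be a finitely generated $R$-module. Let $\delta$ be an operator on $P$ that satisfies the Leibniz rule for an $F$-derivation of $R$ mapping $\fa^n$ into $\fa^{n+1}$ for all $n\geq0$. Suppose that $P/\fa P$ is killed by a polynomial in $\delta$ that splits over $F$. Then $P=\bigoplus_cP_c$, where $c$ runs over its roots and $P_c$ is an $R$-submodule on which $\delta-c$ is topologically nilpotent.
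\item Let $B$ be a Noetherian $k$-algebra, and let $P$ be a finitely generated $B[[t]]$-module without $t$-torsion. Let $\nabla$ be a $B$-linear operator on $P$ that satisfies the Leibniz rule for $\theta$. Suppose that $P/tP$ is killed by a polynomial in $\nabla$ with roots in $\Sigma+\Z$. Let $N$ be the generalized kernel of $q(\nabla)$ on $P[1/t]$. Then $N$ is finitely generated over $B$, and $P[1/t]=N((t))$. If the roots lie in $\Sigma$, then $P=N[[t]]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A power of the polynomial kills $P/\fa^nP$. The generalized eigenspaces in this quotient are $R$-submodules, since the derivation is nilpotent on $R/\fa^n$. Now pass to the limit.

\medskip\noindent
(ii) Decomposing each $P/t^nP$ under $\nabla$ gives $P=\prod_\lambda P^\lambda$ with $\lambda\in\Sigma+\Z$. Each $P^\lambda$ is finitely generated over $B$, and $P^{\sigma+n}=0$ for $n\ll0$. Multiplication by $t$ embeds $P^{\lambda-1}$ in $P^\lambda$, with cokernel $(P/tP)^\lambda$. Both assertions follow.
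\end{proof}

\begin{prop}\label{prop:onevar}
Put $B=B_i$, and let $\cJ\subset\cI_i$. Let $M$ be a finitely generated projective $B((t))$-module with a $B$-linear connection $\nabla=\nabla_\theta$. For a prime $\fp$ of $A$, put $K_\fp=\operatorname{Frac}(B/\fp B)$. Suppose that every $M\otimes K_\fp((t))$ has exponential factors in $\cJ$ and exponents in $\Sigma+\Z$. Then
\[M=\bigoplus_{\varphi\in\cJ}N_\varphi((t)),\]
where $N_\varphi$ is a finitely generated projective $B$-module on which $\nabla-\theta\varphi$ acts and $q(\nabla-\theta\varphi)$ is nilpotent.
\end{prop}
\begin{proof}
We induct on $|\cJ|$. After twisting by some $e^{-\varphi}$, we may assume that $0\in\cJ$. Let $\kappa\geq0$ be the largest pole order in $\cJ$. Set $\delta=t^\kappa\nabla$ and $c_\varphi=(t^\kappa\theta\varphi)(0)\in F_i$.

We claim that $M$ has a $\delta$-stable finitely generated $B[[t]]$-lattice $\Lambda$ such that $\Lambda/t\Lambda$ is killed by a polynomial in $\delta$. Its roots are required to be among the $c_\varphi$ if $\kappa>0$, and in $\Sigma+\Z$ if $\kappa=0$.

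This property passes to extensions. Indeed, take lifts of generators of a lattice in the quotient, and add $t^{-a}$ times a lattice in the submodule, with $a\gg0$. Now $M$ has a finite filtration with quotients of the form $M/\fp M$. So it suffices to prove the claim when $A$, and hence $B$, is a domain.

Let $K=\operatorname{Frac}B$. By hypothesis, $M\otimes K((t))$ has a lattice $\Lambda_K$ with the required property. Set $\Lambda=M\cap\Lambda_K$. The module $M$ is a summand of a free module, and $B((t))\cap K[[t]]=B[[t]]$. Hence $\Lambda$ is finitely generated. Since $\Lambda/t\Lambda$ embeds in $\Lambda_K/t\Lambda_K$, the claim follows.

If $\kappa=0$, Lemma \ref{lem:linear}(ii) gives $M=N((t))$. The module $N$ is a summand of the flat $B$-module $M$, so it is projective. If $\kappa>0$, Lemma \ref{lem:linear}(i) gives $M=\bigoplus_c\Lambda_c[1/t]$. The summand indexed by $c$ satisfies the hypothesis for the set $\{\varphi\in\cJ:c_\varphi=c\}$. This set is smaller than $\cJ$, since the $c_\varphi$ are not all equal.
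\end{proof}

\subsection{Good lattices}

The following is the Deligne--Malgrange lattice, defined in families by conditions in codimension one.

\begin{defn}
A \emph{good lattice} over $A$ is a vector bundle $L$ of rank $r$ on $Y\times S$, with a relative integrable connection on $V\times S$, such that for each $i$:
\begin{enumerate}
\item[(G1)] $L\otimes B_i[[t]]=\bigoplus_{\varphi\in\cI_i}P_{i,\varphi}$, where $P_{i,\varphi}$ is stable under $\nabla_\theta-\theta\varphi$;
\item[(G2)] $q(\nabla_\theta-\theta\varphi)$ is nilpotent on $P_{i,\varphi}/tP_{i,\varphi}$.
\end{enumerate}
\end{defn}

Let $N_{i,\varphi}$ be the generalized kernel of $q(\nabla_\theta-\theta\varphi)$ on $L\otimes B_i((t))$. This operator is injective on the summands indexed by $\varphi'\neq\varphi$, because its leading term there is a unit times a negative power of $t$. So Lemma \ref{lem:linear}(ii) gives $P_{i,\varphi}=N_{i,\varphi}[[t]]$.

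This has two consequences. First, a good lattice is determined by its restriction to $V$, and every horizontal map between two such restrictions extends to the lattices. Second, the tangential components of $\nabla-d\varphi$ commute with $\nabla_\theta-\theta\varphi$, so they preserve $N_{i,\varphi}$. Thus $\nabla-d\varphi$ is logarithmic on $P_{i,\varphi}$.

\begin{prop}\label{prop:lattice}
\leavevmode
\begin{enumerate}[(i)]
\item Every family of type $\tau$ extends to a good lattice.
\item Let $L$ be a good lattice. Let $x_1,\dots,x_n$ be coordinates at a closed point $y\in D$, with $D=\{x_1\cdots x_l=0\}$. Then
\[L\otimes A[[x]]=\bigoplus_{\varphi\in\cI}N_\varphi[[x]],\qquad\nabla=d+d\varphi+\sum_{i\leq l}\Gamma_i\frac{dx_i}{x_i}\quad\text{on }N_\varphi[[x]].\]
Here $N_\varphi$ is a finitely generated projective $A$-module, and the $\Gamma_i$ are commuting endomorphisms of it. We have $q(\Gamma_i)^\nu=0$ for an integer $\nu$ independent of $y$.
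\item The type of $L_z|_V$ is locally constant in $z$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $E$ be a family of type $\tau$. Lemma \ref{lem:generic} and Proposition \ref{prop:onevar} give lattices $L_i\subset E\otimes B_i((t))$ that satisfy (G1) and (G2). Let $L\subset j_*E$ be the sheaf of sections that lie in $L_i$ for every $i$. Since $E$ is a summand of a free module, $L$ embeds in a sum of copies of $\cO_Y(aD)\otimes A$ for some $a$. So $L$ is coherent. It restricts to $E$, and its completion at the generic point of $D_i$ is $L_i$.

Every good lattice is also recovered in this way from its completions $L_i$. We prove that any sheaf obtained in this way has the form stated in (ii). It is then locally free, so this proves both (i) and (ii).

\medskip\noindent
\textit{Step 1: testing sections in codimension one.} Put $R=A[[x]]$ and $\widehat L=L\otimes R$, and write $\mathbf{x}=x_1\cdots x_l$. For $i\leq l$, let $R_i$ be obtained from $R$ by inverting the elements of $\cO_{Y,y}$ not divisible by $x_i$ and then completing along $x_i$. It is an algebra over $B_i[[t]]$.

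By the definition of $L$, the inverted elements act injectively on $L/x_iL$. By flatness they act injectively on $\widehat L/x_i\widehat L$. So $\widehat L/x_i\widehat L$ embeds in $(\widehat L\otimes R_i)/x_i$, and $\widehat L$ embeds in $\widehat L\otimes R_i$. Removing one denominator at a time, we obtain:
\begin{equation}\label{eq:sat}
\text{an element of $\widehat L[1/\mathbf{x}]$ that lies in every $\widehat L\otimes R_i$ lies in $\widehat L$.}
\end{equation}

For $\cJ\subset\cI$, let $Q_i(\cJ)$ be the sum of the $P_{i,\varphi}\otimes R_i$ over the polar parts along $D_i$ that occur in $\cJ$. Call a direct summand $P$ of $\widehat L$ a \emph{$\cJ$-summand} if $P[1/\mathbf{x}]$ is $\nabla$-stable and $P\subset Q_i(\cJ)$ for all $i\leq l$. The module $\widehat L$ is an $\cI$-summand. We show by induction on $|\cJ|$ that every $\cJ$-summand has the required form.

After a twist we may assume that $0\in\cJ$. By the choice of $Y$, the fractional ideal generated at $y$ by $1$ and $\cJ$ is generated by a monomial $x^{-m}$. By \eqref{eq:sat}, the operator $x^m\nabla_\xi$ preserves $P$ for every logarithmic vector field $\xi$.

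\medskip\noindent
\textit{Step 2: the case $m\neq0$.} Choose $a$ with $m_a>0$, and put $\delta=x^m\nabla_{x_a\partial_a}$. For $\varphi\in\cJ$, set
\[u_\varphi=x^mx_a\partial_a\varphi\in\cO_{Y,y},\qquad c_\varphi=u_\varphi(y)=-m_a\,(x^m\varphi)(y).\]
The $c_\varphi$ are not all equal, since $c_0=0$ and some $x^m\varphi$ is a unit. If $m_i>0$, then $\delta$ acts on $P_{i,\varphi}/x_i$ as multiplication by $u_\varphi$. Hence $\prod_{\varphi\in\cJ}(\delta-u_\varphi)$ kills $P/x_iP$. Lemma \ref{lem:linear}(i), applied to the ideal $(x_1,\dots,x_n)$, gives $P=\bigoplus_cP_c$. Put $\cJ_c=\{\varphi\in\cJ:c_\varphi=c\}$.

We claim that $P_c\subset Q_i(\cJ_c)$ for all $i$. If $m_i=0$, then $Q_i(\cJ_c)=Q_i(\cJ)$ and there is nothing to prove. Suppose that $m_i>0$. For $\varphi\notin\cJ_c$, the operator $\delta-u_\varphi$ is invertible on $P_c/x_iP_c$. So $\Delta=\prod_{\varphi\in\cJ_c}(\delta-u_\varphi)$ kills $P_c/x_iP_c$, and is $x_i$-adically topologically nilpotent on $P_c$. On a summand of $Q_i(\cJ)$ outside $Q_i(\cJ_c)$, the operator $\Delta$ acts on each $x_i$-adic graded piece by a unit. The projection of $P_c$ to that summand commutes with $\Delta$, so it is zero. This proves the claim.

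The modules $Q_a(\cJ_c)$ are independent, so $P_c=P\cap Q_a(\cJ_c)$. It follows that $P_c[1/\mathbf{x}]$ is $\nabla$-stable. Thus $P_c$ is a $\cJ_c$-summand, and the induction hypothesis applies to it.

\medskip\noindent
\textit{Step 3: the case $m=0$.} Now $\nabla$ is logarithmic on $P$. By Step 1 and (G2), a fixed power of $q(\nabla_{x_i\partial_i})$ kills $P/x_iP$ for $i\leq l$. Lemma \ref{lem:linear}(ii), with $t=x_1$ and $B=A[[x_2,\dots,x_n]]$, gives $P=N'[[x_1]]$. The module $N'$ is stable under the remaining logarithmic derivations and satisfies the same conditions for them.

Repeat this for $x_2,\dots,x_n$. For $i>l$ the residue of $x_i\nabla_{\partial_i}$ is zero, and we use the set $\{0\}$ in place of $\Sigma$. We obtain $P=N[[x]]$ with $\nabla=d+\sum_{i\leq l}\Gamma_i\,dx_i/x_i$. The finitely generated $A$-module $N$ is a summand of the flat $A$-module $P[1/\mathbf{x}]$, so it is projective.

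\medskip\noindent
(iii) On a germ centered in $V$, the type is $r$ times the trivial class. On a germ centered at $y\in D$, the type is determined by the ranks of the joint generalized eigenspaces of the $\Gamma_i$ on the $N_\varphi$. These eigenspaces are projective $A$-modules. So the type is constant on each connected component of $S$.
\end{proof}

\begin{prop}\label{prop:coherent}
Let $i:W\to X$ be an immersion of a smooth affine variety. Let $E$ be a family of connections on $W$ whose pullback to some finite \'etale cover of $W$ is isosingular. Then $i_+E$ is universally coherent.
\end{prop}
\begin{proof}
The hypothesis on $E$ is stable under smooth pullback and under twisting by connections. By base change, it suffices to show that $i_+(E(s)g^s)$ is coherent for every unit $g$ on $W$. We may assume that $X$ is affine and that $W$ and $S$ are connected.

The module $E$ embeds in the direct image of its pullback along any dominant \'etale morphism from an affine variety. By Lemma \ref{lem:factors}, we are therefore reduced to the following statement: if $E$ is a family of type $\tau$ on $V$, then the direct image of $E(s)g^s$ under any morphism $V\to X$ has coherent cohomology. Choose $Y$ so that this morphism extends to a morphism from $Y$ to a projective closure of $X$. Projective direct images preserve coherence, so it suffices to prove that $j_*E(s)g^s$ is coherent on $Y$.

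Let $L$ be the good lattice of $E$. For a tuple of integers $a=(a_i)$, write $L(a)=L(\sum a_iD_i)$. Fix $a$ so large that $\Sigma$ contains no integer $\geq a_i$, for any $i$. For $a'\geq a$, set
\[b(s)=\prod_i\ \prod_{a_i\leq e<a_i'}q(e-s\ord_{D_i}g)^\nu .\]
This polynomial is nonzero. We claim that $b(s)L(a')g^s\subset\D_{Y,A}[s]\cdot L(a)g^s$. The claim shows that $L(a)g^s$ generates over $k(s)$, which proves the proposition.

By faithful flatness, the claim can be checked over $A[s][[x]]$ at each $y\in D$, on each summand $N_\varphi[[x]]$ of Proposition \ref{prop:lattice}. Write $\varphi$ as a unit times $x^{-m}$, or put $m=0$ if $\varphi$ is regular.

If $m_i>0$, then $x^m\nabla_{x_i\partial_i}$ acts on each $x^{-a''}N_\varphi[[x]]g^s$ as a unit plus a topologically nilpotent operator. So it is bijective there. Hence the submodule generated by $x^{-a}N_\varphi[[x]]g^s$ contains
\[\Lambda(a)=x^{-a}N_\varphi[[x]][1/x^m]\,g^s .\]
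If $m_i=0$, then $\nabla_{\partial_i}$ induces a map $\Lambda(a'')/x_i\Lambda(a'')\to x_i^{-1}\Lambda(a'')/\Lambda(a'')$. Identifying the two sides by means of $x_i$, this map is $\Gamma_i-a_i''+s\ord_{D_i}g$. Its cokernel is killed by $q(a_i''-s\ord_{D_i}g)^\nu$. Raising one index at a time gives the claim.
\end{proof}

\subsection{Boundedness of good lattices}

A more general form of the next proposition is proved in \cite{Moc26}. We give a short argument for our case. The bound on the slopes follows \cite{Sim,Nit93,FH}.

\begin{prop}\label{prop:bounded}
The vector bundles underlying good lattices over $k$ form a bounded family.
\end{prop}
\begin{proof}
Let $H$ be very ample on $Y$, and let $n=\dim Y$. By the theorem of Maruyama and Langer \cite[Thm.~4.4]{Lan}, a set of reflexive sheaves is bounded if $\mu_{\max}$ is bounded above and the three leading coefficients of the Hilbert polynomial take finitely many values. It thus suffices to prove:
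\begin{enumerate}[(a)]
\item the degree of $L$ on a complete intersection curve of given class takes finitely many values, and $\mu_{\max}(L)$ is bounded;
\item if $n\geq2$, then $\mathrm{ch}_2(L)\cdot H^{n-2}$ takes finitely many values.
\end{enumerate}

\noindent\textit{Proof of (a).} Let $L'\subset L$ be a saturated subsheaf that is $\nabla$-stable over $V$. Restrict to a general complete intersection curve $C$. At a point of $C\cap D$, the completion of $L'$ is $\bigoplus N'_\varphi[[t]]$ for subspaces $N'_\varphi\subset N_\varphi$ stable under the residue. The forms $d\varphi$ have no residue. So the residue of the connection on $\det L'$ is a sum of at most $r$ elements of $\Sigma$. By the residue theorem, $\deg L'|_C$ lies in a finite set.

There is an integer $e$, depending only on $\cI$, such that $\nabla L\subset L\otimes\Omega^1_Y(eD)$. Embed $\Omega^1_Y(eD)$ in a sum of copies of $\cO(aH)$. For a step $L_j$ of the Harder--Narasimhan filtration, $\nabla$ induces a linear map $L_j\to(L/L_j)\otimes\Omega^1_Y(eD)$. This map vanishes if the gap between the slopes at $L_j$ exceeds $aH^n$. Let $L_j$ be the first nonzero $\nabla$-stable step. Then $\mu_{\max}(L)\leq\mu(L_j)+raH^n$, and $\mu(L_j)$ is bounded.

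\medskip\noindent
\textit{Proof of (b).} The normal forms of Proposition \ref{prop:lattice} restrict to a general complete intersection surface, and the restriction of $L$ is again a good lattice. So we may assume that $n=2$.

We compute in the adelic resolution \cite{Bei80,HY}. Choose a connection $\nabla_\eta$ on the generic fiber of $L$, and connections $\nabla_C$ and $\nabla_y$, without poles, on the completions of $L$ at all curves $C$ and all closed points $y$. Their differences form a cocycle representing the Atiyah class. Taking the trace of its square gives, up to a universal sign,
\[2\,\mathrm{ch}_2(L)=\sum_{y\in C}\mathrm{res}_{y,C}\,\tr\big((\nabla_\eta-\nabla_C)\wedge(\nabla_C-\nabla_y)\big).\]

Take $\nabla_\eta=\nabla$, and use $\nabla$ at all curves and points not contained in $D$. Only the curves $C=D_i$ contribute. For $y\in D$, let $\nabla_y$ be the connection $d$ in the normal form. For $C=D_i$, put
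\[\nabla_C=\nabla-d\varphi-\Gamma\,dt/t\quad\text{on }P_{i,\varphi},\]
where $\Gamma$ is the linear extension of the action of $\nabla_\theta-\theta\varphi$ on $N_{i,\varphi}$.

Let $y\in C$, with $C=\{x_1=0\}$ near $y$. After completing at $y$, both $\Gamma$ and $\Gamma_1$ are horizontal endomorphisms of $P_{i,\varphi}$ that lift the residue. Their difference maps $N_{i,\varphi}$ into $N_{i,\varphi}\cap tP_{i,\varphi}=0$, so they are equal. Therefore, modulo constant matrices times exact forms,
\[\nabla_\eta-\nabla_C\equiv\Gamma_1\,d\log t,\qquad\nabla_C-\nabla_y\equiv\Gamma_1\,d\log(x_1/t)+\Gamma_2\,d\log x_2 .\]
Here $\Gamma_2=0$ if $y$ is a smooth point of $D$. The product of an exact form and a closed form has no residue. So the term at $(y,C)$ is $\tr(\Gamma_1^2)\ord_y((x_1/t)|_C)+\tr(\Gamma_1\Gamma_2)$. Summing, we get
\[\pm2\,\mathrm{ch}_2(L)=\sum_i\tr(\Gamma_i^2)\,D_i^2+\sum_{i\neq i'}\ \sum_{y\in D_i\cap D_{i'}}\tr(\Gamma_i\Gamma_{i'}).\]
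The residues at each point commute and have eigenvalues in $\Sigma$. So the right side takes finitely many values.
\end{proof}

\subsection{The stack of connections}

\begin{prop}\label{prop:conn}
With the notation of Lemma \ref{lem:factors}, the type $\tau^\circ$ of $E_0|_{V^\circ}$ satisfies \textup{(F)}. The same holds for every dense affine open subset of $V^\circ$.
\end{prop}
\begin{proof}
The conclusion of Lemma \ref{lem:factors} is inherited by dense affine open subsets, so it suffices to treat $V^\circ$. We start with the cover $V$.

By Proposition \ref{prop:bounded}, all good lattices lie in an open substack $[Q/\mathrm{GL}_N]$ of the stack of vector bundles on $Y$, with $Q$ quasiprojective. Connections with poles bounded by $eD$ are the sections of an affine bundle over $Y$, and integrability is a closed condition. So the stack $\mathcal B$ of pairs $(L,\nabla)$ is affine of finite type over $[Q/\mathrm{GL}_N]$, as in \cite[Lemma 2.2]{FH}.

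Condition (G1) defines a closed substack of $\mathcal B$. To see this, follow the induction in Proposition \ref{prop:onevar}. After a twist, (G1) requires that $\delta=t^\kappa\nabla_\theta$ preserve the lattice. If $\kappa>0$, it also requires that $\prod_c(\delta-c)$ vanish modulo $t$, where $c$ runs over the distinct $c_\varphi$. Each requirement is the vanishing of a map of projective $B_i$-modules. This is a closed condition on $S$, since $B_i$ is free over $A$. Where the requirements hold, Lemma \ref{lem:linear}(i) splits the lattice compatibly with base change. Then (G1) is equivalent to the same condition for each summand, with a smaller set of exponential factors.

Given (G1), condition (G2) says that $q(\nabla_\theta-\theta\varphi)^r$ vanishes on $P_{i,\varphi}/t$ after base change to $A_{\mathrm{red}}$. So good lattices form the formal completion of a closed substack of $\mathcal B$ along a smaller closed substack. By Proposition \ref{prop:lattice}, $\Hol_\tau(V)$ is open and closed in this completion. For two families of type $\tau$, the functor $\Hom$ is the closed subscheme of horizontal maps in the affine scheme $\Hom(L,L')$.

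Now let $\mathcal C$ be the stack of families of connections on $V^\circ$ whose pullback to $V$ has type $\tau$. The type $\tau$ is Galois invariant. A descent datum is a finite list of isomorphisms satisfying a cocycle condition, so $\mathcal C$ is affine of finite type over $\Hol_\tau(V)$. Its endomorphism functors are closed subschemes of those on $V$. Every family in $\mathcal C$ is isosingular by Propositions \ref{prop:coherent} and \ref{prop:const}. Hence $\Hol_{\tau^\circ}(V^\circ)$ is open and closed in $\mathcal C$.
\end{proof}

\section{The moduli stack of holonomic $\D$-modules}\label{sec:hol}

\subsection{Duality and extension by zero}

A flat coherent $\D_{X,A}$-module $M$ is a perfect complex. Indeed, $M$ has flat dimension at most $\dim X$ over $\cO_X\otimes A$, and the Spencer resolution then bounds its flat dimension over $\D_{X,A}$. So the dual
\[M^\vee=R\mathcal{H}om_{\D_{X,A}}(M,\D_{X,A})\otimes\omega_X^{-1}[\dim X]\]
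commutes with base change. If the fibers of $M$ are holonomic, Lemma \ref{lem:fiber} shows that $M^\vee$ is a flat coherent module. Duality is an exact involution on such modules.

In this subsection and the next, $X$ is affine, $f\in\cO(X)$, and $j:X_f\to X$ is the inclusion. Fix a smooth closed subvariety $i:W\to X_f$, possibly disconnected. Call a module $\cE$ on $X_f$ \emph{elementary} if $\cE=i_+E$ for an isosingular family of connections $E$ on $W$.

By Proposition \ref{prop:coherent}, $j_*\cE$ is flat and universally coherent. The module $\cE^\vee$ has fibers $i_+(E_z^\vee)$, so it is elementary by Kashiwara's equivalence and Lemma \ref{lem:smooth}(iii). We can therefore define
\[j_!\cE=(j_*\cE^\vee)^\vee .\]
This is a flat coherent module. It is exact in $\cE$ and commutes with base change.

For any $\D_{X,A}$-module $M$, the complex $\RHom(j_!\cE,M)$ is a shift of $(\omega_X\otimes j_*\cE^\vee)\otimes^L_{\D_{X,A}}M$. Since $f$ is invertible on $j_*\cE^\vee$, this depends only on $j^*M$. We obtain the adjunction
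\begin{equation}\label{eq:adj}
\Hom(j_!\cE,M)=\Hom(\cE,j^*M).
\end{equation}

\subsection{Gluing in families}

The constructions here are those of \cite{Bei87}. What has to be proved is that they preserve flatness and isosingularity. Put $\cE_n=\cE\otimes f^s\,k[s]/(s^n)$. This is an iterated extension of $\cE$, so it is elementary. Let $\alpha_n:j_!\cE_n\to j_*\cE_n$ be the canonical map.

\begin{prop}\label{prop:psi}
The modules $\Psi=\operatorname{coker}\alpha_n$ and $\Xi=\operatorname{coker}(s\alpha_n)$ are independent of $n\gg0$. They are functorial in $\cE$ and commute with base change. The module $\Psi$ is supported on $\{f=0\}$. There are exact sequences of flat, universally coherent, isosingular modules
\[0\to j_!\cE\to\Xi\to\Psi\to0,\qquad0\to\Psi\to\Xi\to j_*\cE\to0 .\]
The composite $j_!\cE\to\Xi\to j_*\cE$ is $\alpha_1$, and the composite $\Psi\to\Xi\to\Psi$ is $s$.
\end{prop}
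\begin{proof}
Put $C_n=\operatorname{coker}\alpha_n$. Choose $M_0\subset\cE$ and $b$ as in Lemma \ref{lem:b}, and let $m=\deg b$. The module $C_n$ is supported on $\{f=0\}$, so $f^{a'}M_0f^s$ maps to zero in $C_n$ for $a'\gg0$. The image of $f^aM_0f^s$ is then killed by $\prod_{a\leq e<a'}b(s+e)$. This product vanishes to order at most $m$ at $s=0$. These images generate $C_n$ as $a$ varies, so $s^mC_n=0$ for every $n$.

Since $C_n=C_{n'}/s^nC_{n'}$ for $n'\geq n$, the modules $C_n$ stabilize. The same follows for $\operatorname{coker}(s\alpha_n)$. Cokernels are functorial and commute with base change.

Fix $z$. The kernel of $\alpha_{n,z}$ is dual to the corresponding cokernel for $\cE_z^\vee$. So it is killed by a power $s^{m'}$ independent of $n$. Multiplication by $s^{m'}$ on $\ker\alpha_{n+m',z}$ factors as the transition map to $\ker\alpha_{n,z}$ followed by an injection. We conclude:
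\begin{equation}\label{eq:prozero}
\text{the transition map }\ker\alpha_{n+m',z}\to\ker\alpha_{n,z}\text{ is zero.}
\end{equation}

The source and target of $\alpha_n$ are flat. So there is a surjection $\ker\alpha_{n,z}\to\Tor_1^A(C_n,k(z))$, compatible with the transition maps. For large $n$ the transition maps of the $C_n$ are isomorphisms. Hence \eqref{eq:prozero} forces $\Tor_1^A(\Psi,k(z))=0$. By Lemma \ref{lem:fiber}, $\Psi$ is flat.

We have $\Xi/s\Xi=j_*\cE$ and $s\Xi\cong C_{n-1}=\Psi$. This gives the second exact sequence, and shows that $\Xi$ is flat. The map $\alpha_n$ induces a map $j_!\cE=j_!\cE_n/s\to\Xi$ with cokernel $\Psi$. It is injective on each fiber. Indeed, if $\alpha_{n,z}(e)=s\,\alpha_{n,z}(e')$, then $e-se'$ lies in $\ker\alpha_{n,z}$, so $e$ maps to zero in $j_!\cE_z$ by \eqref{eq:prozero}. By Lemma \ref{lem:fiber} the map itself is injective. This gives the first sequence, and the two composites are as stated by construction.

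Finally, $\Psi$ and $\Xi$ are quotients of $j_*\cE_n$, and $j_!\cE$ is a submodule of $\Xi$. So all these modules are universally coherent. They are isosingular by Proposition \ref{prop:const}.
\end{proof}

\begin{prop}\label{prop:glue}
The following two categories are equivalent, compatibly with base change:
\begin{enumerate}[(a)]
\item flat coherent modules $M$ on $X$ such that $j^*M$ is elementary;
\item tuples $(\cE,\Phi,u,v)$, where $\cE$ is elementary, $\Phi$ is a flat coherent module supported on $\{f=0\}$, and the maps $u:\Psi(\cE)\to\Phi$ and $v:\Phi\to\Psi(\cE)$ satisfy $vu=s$.
\end{enumerate}
For corresponding objects there are exact sequences of flat coherent modules
\begin{equation}\label{eq:G}
0\to\Psi\to G\to M\to0,\qquad0\to j_!\cE\to G\to\Phi\to0 .
\end{equation}
\end{prop}
\begin{proof}
The module $\Xi$ has two submodules, $\Psi$ and $j_!\cE$. By \eqref{eq:adj}, a module $M$ with an isomorphism $j^*M\cong\cE$ is the same as a factorization
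\[j_!\cE\to M\to\Xi/\Psi\]
of the canonical map whose arrows are isomorphisms over $X_f$.

Such a factorization gives $G=\Xi\times_{\Xi/\Psi}M$, with maps $\Psi\oplus j_!\cE\to G\to\Xi$ whose composite is the sum of the two inclusions. Conversely, any $G$ with such maps gives a factorization through $M=G/\Psi$, and $G$ is then the fiber product.

The description in terms of $G$ is symmetric in the two submodules. So it is also equivalent to a factorization $\Psi\to\Phi\to\Xi/j_!\cE=\Psi$ of $s$, where $\Phi=G/j_!\cE$. The condition over $X_f$ says exactly that $\Phi$ vanishes there.

Both inclusions into $\Xi$ have flat cokernel. So the sequences \eqref{eq:G} remain exact after tensoring with any $A$-module. It follows that $M$, $G$ and $\Phi$ are all flat as soon as one of them is, and that the construction commutes with base change. The same holds for coherence.
\end{proof}

\subsection{Stacks of holonomic $\D$-modules}

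We first explain why the type must be fixed, and why the resulting stack is formal.

\begin{example}\label{ex}
Let $A=k[a]$.
\begin{enumerate}[(i)]
\item On $\mathbb{G}_m$, consider the family $\cO\oplus(\cO,d+a\,dx/x)$. The automorphism group of a fiber has dimension $4$ if $a\in\Z$, and dimension $2$ otherwise. This function is not upper semicontinuous. So no algebraic stack locally of finite type can contain this family with its automorphism groups. The exponents must therefore be fixed.
\item On $\mathbb{A}^1$, the family $e^{ax}$ is compatibly trivial over all the rings $k[a]/(a^n)$, but its fibers at $a\neq0$ are nontrivial. So $\mathrm{Isom}(\cO,e^{ax})$ is not an algebraic space locally of finite type. The exponential factors cannot vary freely either.
\item Let $\tau$ be the type of $\cO$ on $\mathbb{G}_m$. By Proposition \ref{prop:lattice}, a family of type $\tau$ is locally on the base of the form $d+a\,dx/x$ with $a$ nilpotent. Thus $\Hol_\tau(\mathbb{G}_m)=\widehat{\mathbb{A}}^1\times B\mathbb{G}_m$.
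\end{enumerate}
\end{example}

\begin{thm}\label{thm:main}
Let $X$ be a smooth variety, and let $\tau$ be the type of a holonomic module on $X$. Then $\tau$ satisfies \textup{(F)}. In particular $\Hol_\tau(X)$ is a formal quotient stack of finite type. Moreover, if $M$ is a family of type $\tau$, then $M$ and $M^\vee$ are universally coherent.
\end{thm}
\begin{proof}
Suppose first that $X$ is affine. Let $M_0$ be a module of type $\tau$, with support $Z$. By Lemmas \ref{lem:smooth}(i) and \ref{lem:fiber}, every family of type $\tau$ is supported on $Z$. We induct on $\dim Z$. If $Z$ is empty, the only family is $0$.

Choose $f\in\cO(X)$ that does not vanish identically on any component of $Z$, and such that:
\begin{itemize}
\item $W=Z\cap X_f$ is smooth, and $j^*M_0=i_+E_0$ for a connection $E_0$ on $W$;
\item each component of $W$ lies in an open subset $V^\circ$ as in Lemma \ref{lem:factors}.
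\end{itemize}
The set $Z'=Z\cap\{f=0\}$ has smaller dimension than $Z$.

Let $\mathcal C$ be the stack of families of connections on $W$ with the type of $E_0$. By Proposition \ref{prop:conn}, applied to each component, it is a formal quotient stack of finite type. Let $M$ be a family of type $\tau$. By Kashiwara's equivalence and Lemma \ref{lem:smooth}, we have $j^*M=i_+E$ with $E$ in $\mathcal C$. So Proposition \ref{prop:glue} applies to $M$.

By Proposition \ref{prop:psi}, the types of $\Psi(\cE)$ and $j_!\cE$ are locally constant on $\mathcal C$. Since $\mathcal C$ is quasicompact, it is a finite disjoint union of open and closed substacks $\mathcal C_a$ on which both types are constant. By \eqref{eq:G}, the fibers of $M$ are holonomic if and only if those of $\Phi$ are. Over $\mathcal C_a$, the module $M$ has type $\tau$ if and only if $\Phi$ has type
\[\tau_a=\tau+\tau_{\Psi}-\tau_{j_!\cE}.\]
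If no holonomic module has type $\tau_a$, we discard $\mathcal C_a$. Otherwise the modules of type $\tau_a$ are supported on $Z'$, and so is $\Psi$. The induction hypothesis applies to $\Phi$, to $\Psi$ and to their sum.

It follows that $\Hol_{\tau_a}(X)$ is a formal quotient stack of finite type, and that the functors of homomorphisms between $\Psi$ and $\Phi$ are affine of finite type. Proposition \ref{prop:glue} gives a morphism
\[\Hol_\tau(X)\longrightarrow\coprod_a\ \mathcal C_a\times\Hol_{\tau_a}(X).\]
Its fiber over $(E,\Phi)$ is the closed subscheme $\{vu=s\}$ of $\Hom(\Psi,\Phi)\times\Hom(\Phi,\Psi)$. So the morphism is affine of finite type, and $\Hol_\tau(X)$ is a formal quotient stack of finite type. Similarly, $\End(M)$ is the closed subscheme of $\End(E)\times\End(\Phi)$ consisting of the pairs that commute with $u$ and $v$. This proves (F).

The module $j_!\cE$ is universally coherent by Proposition \ref{prop:psi}, and $\Phi$ is so by induction. By \eqref{eq:G}, the same holds for $G$ and its quotient $M$. Dually, $G^\vee$ is an extension of $j_*\cE^\vee$ by $\Phi^\vee$, and $M^\vee$ is a submodule of $G^\vee$. So $M^\vee$ is universally coherent. This finishes the affine case.

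\medskip
For general $X$, choose a finite affine open cover $(U_a)$. The intersections are affine. Every germ lies generically in some $U_a$, so the type can be checked on the cover. A family of type $\tau$ thus consists of families on the $U_a$, together with isomorphisms on the overlaps that satisfy the cocycle condition. By the affine case, $\Hol_\tau(X)$ is affine of finite type over $\prod_a\Hol_\tau(U_a)$, and $\End(M)$ is closed in $\prod_a\End(M|_{U_a})$. Universal coherence is local on $X$.
\end{proof}

Over a local Artinian $k$-algebra, every flat deformation of a module of type $\tau$ is a family of type $\tau$. So $\Hol_\tau(X)$ has the full deformation theory of each of its points, as stated in the introduction.

\subsection{Functoriality for isosingular families}

\begin{thm}\label{thm:ops}
Let $M$ be a flat coherent $\D_{X,A}$-module with holonomic fibers. Then $M$ is isosingular if and only if it is universally coherent. In that case:
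\begin{enumerate}[(i)]
\item The dual $M^\vee$ is isosingular.
\item Let $T$ be one of the functors $f_+$ or $Lf^*$. If $T(M_z)$ is concentrated in one degree $i$ independent of $z$, then $H^iT(M)$ is isosingular and commutes with base change. In particular the Fourier transform is an automorphism of $\coprod_\tau\Hol_\tau(\mathbb{A}^n)$.
\item If $N$ is also isosingular, then $\RHom_{\D_{X,A}}(M,N)$ is a perfect complex of $A$-modules that commutes with base change. In particular the loci $\{z:\dim\Ext^i(M_z,N_z)\geq d\}$ are closed.
\end{enumerate}
\end{thm}
\begin{proof}
The equivalence and part (i) follow from Theorem \ref{thm:main} and Proposition \ref{prop:const}.

\medskip\noindent
(ii) The complex $T(M)$ commutes with derived base change, and it has universally coherent cohomology by Lemma \ref{lem:ops}. By Lemma \ref{lem:fiber}, it is a flat module in degree $i$. Proposition \ref{prop:const} applies to it. The Fourier transform is an exact equivalence, and it is composed of a smooth pullback, a twist by a connection and a direct image.

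\medskip\noindent
(iii) The external product $M^\vee\boxtimes_AN$ is flat and coherent. Its type along a germ is the product of the types of the factors along the two projections. So it is isosingular, and hence universally coherent. Up to a shift, $\RHom(M,N)$ is obtained from it by pulling back to the diagonal and taking the direct image to a point. By Lemma \ref{lem:ops}, the result has finitely generated cohomology. Both functors have bounded amplitude and commute with derived base change. So the result has finite Tor dimension, and is perfect.
\end{proof}

In dimension one, the invariance of moduli spaces under the Fourier transform was observed by Arinkin \cite{Ari}.

\subsection{The good moduli space}

We use the criterion of Alper, Halpern-Leistner and Heinloth \cite[Thm.~A and \S5]{AHH}. An algebraic stack of finite type over $k$ with affine diagonal has a separated good moduli space if and only if it is $\Theta$-reductive and $\mathsf S$-complete. Both conditions may be tested on discrete valuation rings essentially of finite type over $k$. The verification below follows \cite[\S7]{AHH}.

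\begin{thm}\label{thm:gms}
The algebraic stack $\Hol_\tau(X)_{\mathrm{red}}$ has a separated good moduli space. Its $k$-points correspond bijectively to the isomorphism classes of semisimple holonomic modules of type $\tau$.
\end{thm}
\begin{proof}
Let $R$ be a discrete valuation ring as above, with fraction field $K$. Write $R=A_{(\pi)}$ with $A$ smooth. We shrink $\Spec A$ around the prime $(\pi)$ whenever needed. By generic freeness and Lemma \ref{lem:fiber}, a coherent module without $\pi$-torsion becomes flat after shrinking. All the test schemes below are reduced, so it suffices to construct families of type $\tau$ over them. The extensions are unique because the diagonal is affine.

For $\Theta$-reductivity, we are given a family $M$ over $R$ and a finite filtration of $M_K$. Intersect the filtration with $M$. The quotients have no $\pi$-torsion, so we may assume that they are flat over $A$. The Rees module is then a flat coherent $\mathbb{G}_m$-equivariant family over $A[x]$. Its fibers are the modules $M_z$ and $\operatorname{gr}M_z$, which have type $\tau$ by additivity. This is the required extension.

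For $\mathsf S$-completeness, we are given two families $M$ and $M'$ over $R$ with $M_K=M'_K$. Consider the graded module
\[\mathcal M=\bigoplus_{n\in\Z}\big(M\cap\pi^nM'\big)\quad\text{over }A[u,v]/(uv-\pi),\]
where $u$ acts by inclusion and $v$ by multiplication by $\pi$. It is coherent, because $M$ and $M'$ are commensurable. Where $u$ or $v$ is invertible, it is the pullback of $M$ or $M'$.

The sequence $u,v$ is regular on $\mathcal M$. The quotient $\mathcal M/(u,v)$ is the graded module of the finite filtration of $M/\pi M$ by the images of the $M\cap\pi^nM'$. After shrinking, its pieces are flat over $A/\pi$. So $\mathcal M$ is flat by Lemma \ref{lem:fiber}, and its fibers have type $\tau$ by additivity. This is the required extension, so the good moduli space exists.

Its $k$-points are the closed $k$-points of the stack. A Jordan--H\"older filtration degenerates any module to its semisimplification, so closed points are semisimple. Conversely, by the Hilbert--Mumford criterion \cite[\S3]{AHH}, every module degenerates to a closed point along a morphism from $[\mathbb{A}^1/\mathbb{G}_m]$. Such a morphism is a filtration of the module. The graded module of a filtration of a semisimple module is isomorphic to the module itself. Hence semisimple modules are closed points.
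\end{proof}

\end{document}
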